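\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\title{Generators of simple Lie algebras\\ in characteristics 2 and 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newenvironment{stmt}[1]{\par\smallskip\noindent{\bf #1.}\ \it}{\par\smallskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\FF}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gs}{\mathfrak{s}}
\newcommand{\gu}{\mathfrak{u}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\psl}{\mathfrak{psl}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\begin{abstract}
We determine the minimal number of generators of every finite-dimensional simple Lie algebra over an algebraically closed field. It equals $2$ with exactly three exceptions, for which it equals $3$: the algebra $\psl_3$ in characteristic $3$, and $\psl_4$ and the $26$-dimensional algebra of type $D_4$ in characteristic $2$. The new cases are those of characteristics $2$ and $3$, where no classification of the simple Lie algebras is available.
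\end{abstract}

\maketitle

\section*{Introduction}

Two elements suffice to generate any finite simple group \cite{St,AG}, and the proof depends on the classification of these groups. The corresponding question for finite-dimensional simple Lie algebras was raised in \cite[Question 2.3]{GKPS}; see also \cite[Problem 5]{PS}. In characteristic $0$ the answer is positive, by a theorem of Kuranishi \cite{Ku}. Bois \cite{Bo} obtained the same answer over algebraically closed fields of characteristic $p>3$, by going through the Block--Wilson--Strade--Premet classification.

In characteristics $2$ and $3$ there is no such list to go through, and the answer is not always positive. Cantor, Jezernik and Zozaya \cite{CJZ} found that $\psl_3$ in characteristic $3$ and $\psl_4$ in characteristic $2$ need three generators, while the other simple algebras $\psl_n$ need two. Choudhary, Kishnani and Singh \cite{CKS} treated the remaining split simple Chevalley algebras over finite fields of odd characteristic. These results concern explicitly given algebras. Here we answer the question for all simple Lie algebras.

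In characteristic $2$, let $\gd$ be the ideal of the Lie algebra of type $F_4$ generated by the short root vectors. It is simple of dimension $26$, and isomorphic to the Chevalley algebra of type $D_4$ modulo its centre \cite{Ho}.

\begin{stmt}{Theorem A}
Let $L$ be a finite-dimensional simple Lie algebra over an algebraically closed field of any characteristic $p$. Then $L$ is generated by $2$ elements, unless
\begin{itemize}
\item $p=3$ and $L\simeq\psl_3$, or
\item $p=2$ and $L\simeq\psl_4$ or $L\simeq\gd$.
\end{itemize}
Each of these three algebras is generated by $3$ elements and not by $2$.
\end{stmt}

\begin{stmt}{Corollary B}
An absolutely simple Lie algebra $L$ over an infinite field is generated by $3$ elements. It is generated by $2$ elements if and only if it is not a form of one of the three algebras above. In that case $\dim H^1(L,V)\le\dim V$ for every non-trivial irreducible module $V$, and $\dim\operatorname{Der}L\le 2\dim L$.
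\end{stmt}

For $p=0$ and $p>3$ we quote \cite{Ku,Bo}. For $p=2,3$, the only classification result on simple Lie algebras that we use is Skryabin's theorem on toral rank one \cite{Sk}. In particular, we do not use the classification in toral rank two announced by Grishkov and Premet.

The idea of the proof is as follows. If a subalgebra $S$ has two generators, the relations between them make $2\dim V-\dim Z^1(S,V)$ non-negative for every module $V$. By deforming the generators, one can adjoin that many new vectors ``of type $V$'' to $S$ and keep two generators. We repeatedly adjoin two generic vectors of each type. The available numbers add up when composition factors merge, so the process can go on as long as enough merging takes place. A module which fails to merge turns out to be a projective representation of the whole of $L$. This bounds the root spaces of $L$, and hence the number of vectors which remain to be adjoined.

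The paper has five parts. Section 1 studies the roots of a general torus, by means of the toral stabilizer of \cite{Fa,BFS} and toral switching. Section 2 sets up the process of adjoining vectors. Counting generators by cocycles is a Lie version of a method of Gasch\"utz \cite{Ga} and Aschbacher--Guralnick \cite{AG}. Section 3 bounds root spaces in terms of a projective representation; it uses sandwich elements, an idea due to Kostrikin. Section 4 proves $2$-generation in characteristic $3$, and in characteristic $2$ for toral rank at least $4$. Section 5 treats ranks $2$ and $3$, where composition algebras appear and produce the exceptions.

\section{Tori and roots}

Until \ref{end}, the field $k$ is algebraically closed of characteristic $p\in\{2,3\}$.

\subsection{Tori of maximal dimension}

\subsubsection{\bf Conventions}
Algebras and modules are finite-dimensional, and modules over restricted Lie algebras are restricted. We write $\langle E\rangle_p$ for the restricted subalgebra generated by $E$, and $x_s$ for the semisimple part of $x$. A subalgebra is \emph{nil} if its elements are nilpotent. By Jacobson's theorem, a set of nilpotent operators which is closed under brackets generates a nilpotent associative algebra. ``General'' means ``in a suitable dense open set''. Generation is an open condition \cite[1.1.3]{Bo}, so we may enlarge the algebraically closed ground field at will.

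\subsubsection{}\label{tori}
Let $\g$ be restricted and let $T$ be a torus of maximal dimension $r$, the \emph{toral rank} of $\g$. Its weights form a group $\Lambda\simeq\FF_p^r$. We use the following facts from \cite{SF,FV,Fa}; see also \cite[Sections 1, 2]{BFS}.

The algebra $\g_0$ is nilpotent, and its semisimple elements form $T$. We put $\beta(h)=\beta(h_s)$ for $h\in\g_0$ and $\beta\in\Lambda$. If $\gn$ is a restricted ideal, then $T\cap\gn$ and the image of $T$ have maximal dimension in $\gn$ and $\g/\gn$. By Jacobson's theorem, a $T$-stable restricted subalgebra meeting $T$ trivially is nil.

The scheme of restricted embeddings $T\to\g$ is smooth. Let $\cX(\g)$ be the component containing the inclusion, and let $W(\g)\subseteq GL(\Lambda)$ be its stabilizer. Every torus of dimension $r$ is the image of a point of $\cX(\g)$, and the semisimple part of a general element of $\g$ generates such a torus. The weight spaces of a module form vector bundles on $\cX(\g)$, labelled by $\Lambda$ and permuted by $W(\g)$. Each $x\in\g$ defines a vector field $\varphi\mapsto[x,\varphi]$ on $\cX(\g)$.

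\subsubsection{\bf Toral switching}\label{switch}
Let $x\in\g_\alpha$, $\alpha\ne0$, and $A=\langle x^{[p]}\rangle_p$. If $s\in k$ and $h\in A$ satisfy $h-h^{[p]}=s^px^{[p]}$, then
$$t\longmapsto t+\alpha(t)(sx+h)\qquad(t\in T\text{ toral})$$
defines an embedding of $T$. The pairs $(s,h)$ form an \'etale cover of the affine line, whose group consists of the toral elements of $A$. Its cyclic quotients $\xi-\xi^p=cs^p$, $c\neq0$, are irreducible, so it is connected. Thus all these embeddings lie in $\cX(\g)$. Taking $s=0$, we see that $W(\g)$ contains the maps $\beta\mapsto\beta+\beta(\tau)\alpha$ for $\tau\in A$ toral.

\subsubsection{}\label{skr}
The \emph{absolute toral rank} of a simple Lie algebra is the toral rank of its $p$-envelope in its derivation algebra. It is positive, by Engel's theorem.

\begin{stmt}{Theorem {\rm(Skryabin \cite{Sk})}}
A simple Lie algebra of absolute toral rank one does not exist if $p=2$, and is $\fsl_2$ or $\psl_3$ if $p=3$.
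\end{stmt}

From now on $L$ is simple of absolute toral rank $r\ge2$. Let $G$ be its $p$-envelope, $T\subseteq G$ a torus of dimension $r$, and $W=W(G)$. Then $[G,G]\subseteq L$ and $G_\alpha=L_\alpha$ for $\alpha\ne0$. Roots are non-zero by convention, and they span $\Lambda$. We take $T$ general: each of the finitely many closed conditions on $\cX(G)$ considered below holds at $T$ only if it holds everywhere. These conditions are then permuted by $W$.

\subsubsection{}\label{ideal}
\begin{stmt}{Lemma}
\begin{enumerate}
\item If $\Lambda'\subsetneq\Lambda$ is a subgroup and $\gamma\in\Lambda'$, then $L_\gamma=\sum_{\alpha\notin\Lambda'}[L_\alpha,L_{\gamma-\alpha}]$.
\item Let $Z_\alpha\subseteq L_\alpha$, $\alpha\neq0$, be subspaces with $[Z_\alpha,L_\beta]\subseteq Z_{\alpha+\beta}$ for all independent $\alpha,\beta$. Then all $Z_\alpha=0$, or all $Z_\alpha=L_\alpha$.
\end{enumerate}
\end{stmt}

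\pf The $L_\alpha$ with $\alpha\notin\Lambda'$ and their brackets span a non-zero ideal. This gives (1). By the Jacobi identity, $\sum Z_\alpha+\sum[Z_\alpha,L_{-\alpha}]$ is an ideal: to treat $L_\beta$ with $\beta\in\FF_p\alpha$, first rewrite it using (1) with $\Lambda'=\FF_p\alpha$. This gives (2).

\subsection{Sections of rank one}

\subsubsection{}\label{section}
For $\alpha\ne0$ put $\gn_\alpha=\langle L_\alpha,L_{-\alpha}\rangle_p$ and $T_\alpha=T\cap\gn_\alpha$. Let $C_\alpha\subseteq T_\alpha\cap\ker\alpha$ be the torus generated by all $(x^{[p]})_s$, $x\in L_\alpha$. A single general $x$ suffices to generate it. The conditions $\beta(T_\alpha)=0$ and $\beta(C_\alpha)=0$ are closed on $\cX(G)$.

\begin{stmt}{Lemma}
Let $U$ be an irreducible module for $\gh=T+\gn_\alpha$, with a weight vanishing on $C_\alpha+C_{-\alpha}$. Then the image of $\gn_\alpha$ in $\gl(U)$ is zero, or $p=3$ and it is $\fsl_2$ or $\psl_3$.
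\end{stmt}

\pf Let $\ga\subseteq\gl(U)$ be the image of $\gh$ plus the scalars. The torus $\ker\alpha$ is central in $\gh$, so it is constant along $\cX(\gh)\subseteq\cX(G)$. By closedness, the root vectors of every torus of dimension $r$ in $\gh$ act nilpotently on $U$. Passing to the semisimple part of $y$, we get:
\begin{equation}\label{N}
\text{if $y,a\in\ga$ and $[y,a]=a$, then $a$ is nilpotent.}
\end{equation}
Fix a toral $t\in T$ with $\alpha(t)=1$. There are no $a\in\ga_\alpha$, $b\in\ga_{-\alpha}$ with $[b,a]=1$, since then $[t,a]=a$ and $[t+b,a+1]=a+1$.

Let $J\supseteq k$ be an abelian ideal of $\ga$. The $p$-th power of $a\in J$ is central, so $a$ has a single eigenvalue $\chi(a)$, linear in $a$. By \eqref{N}, the subalgebra $\{y\mid\chi([y,J])=0\}$ contains all semisimple elements. It is $T$-stable, so by \ref{switch} it contains all root vectors, and equals $\ga$. Hence $\ker\chi$ is a nil ideal and $J=k$.

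A non-zero abelian ideal of $\ga/k$ would therefore lift to a Heisenberg algebra with centre $k$. This algebra is not centralized by $T$, as it would then be central. So it contains $a,b$ as above, which is impossible.

Thus $\ga/k$ is zero, or semisimple of toral rank one. In the second case no non-zero ideal is nil, so the $p$-closure of such an ideal contains $t$, and the ideal contains the root spaces. These therefore generate the unique minimal ideal $\gs$. Its $p$-envelope is $\ga/k$, so $\gs$ is simple. By \ref{skr}, $p=3$ and $\ga/k=\gs$ is $\fsl_2$ or $\psl_3$. In particular $\ga_0=kt+k$.

If $x\in\ga_\alpha$ and $x'\in\ga_{-\alpha}$ satisfy $[x,x']=t+\lambda$, they generate a copy of $\fsl_2$. By \eqref{N} its $\ad$-nilpotent elements act nilpotently. So its $p$-character on each composition factor of $U$ is zero, and $\lambda\in\FF_3$. These pairs form an irreducible variety, so $\lambda$ is constant and $[\ga_\alpha,\ga_{-\alpha}]=k(t+\lambda)$. Cubes of root vectors are nilpotent scalars, hence zero. The image of $\gn_\alpha$ is therefore isomorphic to $\gs$.

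\subsubsection{}\label{refl}
\begin{stmt}{Proposition}
We have $T_\alpha\cap\ker\alpha=C_\alpha+C_{-\alpha}$, and $T_\alpha=C_\alpha$ if $p=2$. The torus $T_\alpha$ is spanned by toral elements $\tau$ such that $\beta\mapsto\beta+\beta(\tau)\alpha$ belongs to $W$.
\end{stmt}

\pf The first sentence follows from Lemma \ref{section}, because $T_\alpha\cap\ker\alpha$ acts on $U$ by scalars. By \ref{switch}, it remains to find a suitable $\tau$ with $\alpha(\tau)=1$ when $p=3$ and $\alpha(T_\alpha)\ne0$.

The lemma, applied to a module with weight $\alpha$, shows that $\gh$ maps onto $\fsl_2$ or $\psl_3$. Hence the non-zero eigenvalues of $\ad y$ on $\gh$ are $\pm\sqrt{q(y)}$, for an irreducible quadratic form $q$. The pairs $(\varphi,y)$ with $\varphi\in\cX(\gh)$ and $y$ centralizing $\varphi(T)$ form an irreducible variety dominating $\gh$. Its general fibres are the orbits of $W(\gh)$. If this group fixed $\alpha$, some $3^e$-th power of $\alpha(y)=\sqrt{q(y)}$ would be a rational function of $y$, which is absurd.

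So some $w\in W(\gh)$ sends $\alpha$ to $-\alpha$. It acts trivially on $\ker\alpha$ and on the torus $\gh/\gn_\alpha=T/T_\alpha$. Hence it has the required form.

\subsection{The toral stabilizer}

\subsubsection{}\label{irred}
\begin{stmt}{Proposition}
The subgroup generated by the pseudo-reflections in $W$ is irreducible on $\Lambda$.
\end{stmt}

\pf Suppose $\Lambda'\subsetneq\Lambda$ is stable and $\delta\in\Lambda'$. By \ref{refl}, $\delta(T_\alpha)=0$ for all $\alpha\notin\Lambda'$. For these $\alpha$, the sum of the restricted ideals $\gn_\alpha\cap G_0$ of $G_0$ contains $L_0\supseteq[G_0,G_0]$, by \ref{ideal}. Hence $\delta$ is linear on $G_0$ and zero on $L_0$. Extend it to a linear form on $G$ vanishing on $L$. By Jacobson's formula, $f(y)=\delta(y^{[p]})-\delta(y)^p$ is $p$-semilinear on $G$.

Fix $\alpha\notin\Lambda'$. Then $f$ vanishes on $G_0$ and on $L_{\pm\alpha}$, so $\delta$ is a restricted homomorphism on $H=G_0+\gn_\alpha$. Let $\varphi\in\cX(H)$. The form $\delta$ agrees on $\varphi(T)$ with the weight $\delta$, since its values on toral elements are locally constant. Let $y$ be a root vector for $\varphi$, of weight $\beta\notin\Lambda'$. Then $y^{[p]}$ centralizes $\ker\alpha$, so it lies in $H$. The weight $\delta$ vanishes on its semisimple part, by closedness. Thus $f(y)=0$.

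Differentiating along the vector field of $x\in L_\alpha$ gives $f([L_\alpha,L_\beta])=0$. By \ref{ideal}, $f$ vanishes on $L$. So $\delta$ vanishes on $L_0$ and on the $p$-th powers of root vectors. These generate $G_0$, whence $\delta=0$.

\subsubsection{}\label{mcl}
Any non-empty $W$-stable set of transvections in $W$ also generates an irreducible group $W'$. Indeed, $\Lambda$ is a semisimple $W'$-module without fixed vectors, by Clifford's theorem. A transvection acts non-trivially on just one simple summand. So the summands are pairwise non-isomorphic, of dimension at least $2$. No pseudo-reflection can move such a summand to another one, and \ref{irred} applies.

\begin{stmt}{Theorem {\rm(McLaughlin \cite{M1,M2})}}
Let $W'\subsetneq SL(\Lambda)$ be irreducible and generated by transvections. Then $r\ge4$ is even and $W'$ preserves a symplectic form $\omega$. If $p=3$ then $W'=Sp(\Lambda)$. If $p=2$ then $W'$ is $Sp(\Lambda)$, an orthogonal group, or a symmetric group $S_{r+1}$ or $S_{r+2}$ on its natural irreducible module.
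\end{stmt}

For $p=2$ we read off the following. If $r\ge6$, the centres of the transvections of $W'$ form one orbit, of size at least $r(r+1)/2$. All orbits on $\Lambda\smallsetminus\{0\}$ then have size at least $8$, except for one orbit of size $7$ when $W'=S_7$. If $r=4$, then $W'$ is $Sp_4(\FF_2)$ or $S_5$.

\subsubsection{}\label{caseR}
\begin{stmt}{Proposition}
If all $C_\alpha$ are zero, then $L$ is generated by $2$ elements.
\end{stmt}

\pf Since $T=\sum T_\alpha$, we have $p=3$ by \ref{refl}. Each non-zero $T_\alpha$ is spanned by a toral element $t_\alpha$ with $\alpha(t_\alpha)=1$, and gives a reflection in $W$.

Distinct lines $\FF_3\alpha$ give distinct non-zero $T_\alpha$. Otherwise the product of two reflections is a transvection. Then by \ref{mcl} the group $W$ contains a transvection with centre $\alpha$. It must stabilize the hyperplane $T_\alpha^\perp$, which is impossible as this hyperplane does not contain $\alpha$.

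By \ref{section}, $\gn_\alpha$ is $0$, $\fsl_2$ or $\psl_3$ modulo a nil ideal. The weight $\alpha$ part of this ideal is
$$Z_\alpha=\{x\in L_\alpha\mid [x,x']\text{ is nilpotent for all }x'\in L_{-\alpha}\}.$$
Let $\alpha,\beta$ be independent, $x\in Z_\alpha$, $y\in L_\beta$ and $z\in L_{-\alpha-\beta}$. By the Jacobi identity, $[[x,y],z]$ is nilpotent modulo the restricted ideal $\gn_\beta\cap G_0$ of $G_0$. So its semisimple part lies in $T_\beta\cap T_{\alpha+\beta}=0$. By \ref{ideal} all $Z_\alpha$ vanish. Hence every root $\alpha$ has $T_\alpha\neq0$ and multiplicity $1$ or $3$.

We exclude multiplicity $3$. For roots $\alpha,\beta$, the conditions $\alpha(t_\beta)=0$ and $\beta(t_\alpha)=0$ are equivalent, since a reflection fixing $\alpha$ fixes $t_\alpha$. The irreducible modules of $\psl_3$ have dimensions $1,7,27$, and the second is the adjoint module. So if $\dim L_\alpha=3$, an $\alpha$-string on which $t_\alpha$ is non-zero has the adjoint module as a composition factor. Its two weights with non-zero value on $t_\alpha$ then have multiplicity $3$.

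Suppose $\dim L_\alpha=3$. By \ref{ideal}(1) there is such a string $X=L_{\gamma-\alpha}+L_\gamma+L_{\gamma+\alpha}$ with $\gamma\notin\FF_3\alpha$ and $\gamma(t_\alpha)=0$. Put $\beta=\gamma+\alpha$. By the symmetry above, $t_\beta$ vanishes on none of $\alpha,\beta,\gamma$, so it vanishes on $\alpha-\gamma$. The $\beta$-string $\{-\alpha,\gamma,\alpha-\gamma\}$ now shows that $\dim L_\gamma=3$ and $[L_\beta,L_{-\alpha}]=L_\gamma$.

Thus the $\gn_\alpha$-module $X$ has composition factors of dimensions $7,1,1$, and no quotient concentrated in weight $\gamma$. It therefore has a submodule $kd\subseteq L_\gamma$, and $[d,L_\alpha]=0$. But the $\gamma$-string through $\alpha$ has an adjoint composition factor whose zero weight is $\alpha$. So $[d,L_\alpha]\ne0$, a contradiction.

All root spaces are therefore lines, and we conclude as in \cite{Ku,Bo}. The semisimple parts of the elements of $L_0$ generate $T$, so a general $y\in L_0$ separates the weights. Then $y$ and a sum of non-zero vectors, one from each root space, generate $L$.

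\section{Enlarging a subalgebra with two generators}

\subsection{Cocycles}

\subsubsection{}
Call a restricted subalgebra $S\subseteq G$ \emph{admissible} if $S=\langle y_1,y_2\rangle_p$ with $y_1,y_2\in L$. If $G$ is admissible, then $y_1,y_2$ generate an ideal of $G$ contained in $L$, so they generate $L$.

For an $S$-module $V$, let $Z(S,V)$ be the space of restricted $1$-cocycles, and put
$$b_S(V)=2\dim V-\dim Z(S,V).$$
This is non-negative if $S$ is admissible.

\subsubsection{}\label{absorb}
\begin{stmt}{Lemma}
Let $S$ be admissible, $N\subseteq L$ an $S$-submodule and $S'=\langle S,N\rangle_p$. Put $h(V)=\dim\Hom_S((N+S)/S,V)$.
\begin{enumerate}
\item If $h(V)\le b_S(V)$ for all irreducible $V$, then $S'$ is admissible.
\item If an $S'$-module $X$ has $S$-composition factors $V_i$, counted with multiplicity, then $b_{S'}(X)\ge\sum_i\big(b_S(V_i)-h(V_i)\big)$.
\end{enumerate}
\end{stmt}

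\pf Let $\gu$ be the restricted enveloping algebra of $S$. For a restricted Lie polynomial $f$ we have
$$f(y_1+sv_1,y_2+sv_2)\equiv f(y_1,y_2)+s(\partial_1f\cdot v_1+\partial_2f\cdot v_2)\pmod{s^2},$$
with Fox derivatives $\partial_if\in\gu$. Let $R\subseteq\gu^2$ be the submodule generated by the pairs $(\partial_1f,\partial_2f)$ with $f(y_1,y_2)=0$. Then $Z(S,V)$ is the space of homomorphisms $\gu^2\to V$ vanishing on $R$. So an irreducible $V$ occurs exactly $b_S(V)$ times in the image of $R$ in $(\gu/\operatorname{rad}\gu)^2$.

Under the hypothesis of (1), there is thus a homomorphism from $\gu^2$ to the largest semisimple quotient of $(N+S)/S$ which is surjective on $R$. Lift it to a homomorphism $\theta:\gu^2\to N$, given by $v_1,v_2\in N$. By Nakayama's lemma, $\theta(R)+S=N+S$.

Consider the limit at $s=0$, in the Grassmannian of $S'$, of the subalgebras $\langle y_1+sv_1,y_2+sv_2\rangle_p$ for general $s$. It is a restricted subalgebra. It contains $y_1,y_2$, and the limit of $s^{-1}f(y_1+sv_1,y_2+sv_2)$ for every relation $f$. So it contains $S+\theta(R)$ and equals $S'$. This proves (1).

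A cocycle of $S'$ vanishing on $S$ is determined by the $S$-homomorphism it induces on $(N+S)/S$. Left exactness of $Z(S,-)$ and of $\Hom$ now gives (2).

\subsection{Modules which do not grow}

\subsubsection{}\label{round}
Let $S\supseteq T$ be a restricted subalgebra generated by root vectors, with restricted enveloping algebra $\gu$. The trivial module $k$ is the only irreducible module without non-zero weights, and $b_S(k)=2$. We assume that every other irreducible module has two independent weights.

Decompose the weight idempotents of $T$ into primitive idempotents of $\gu$. For each non-trivial irreducible module choose one of these, of non-zero weight, which does not kill it. Let $\eps$ be their sum. Thus $\dim\eps V=1$ for $V$ irreducible and non-trivial, and $\eps k=0$. For any module $M$, the quotient $M/\gu\eps M$ has only the weight zero.

Put $\Phi=\eps L=\eps G$. Let $z_1,z_2$ be independent generic points of $\Phi$ over $k$, with coordinates in an algebraically closed field $K$. We set
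$$S'=\langle S,z_1,z_2\rangle_p\subseteq G_K .$$
This algebra is again generated by root vectors.

\subsubsection{}\label{linear}
\begin{stmt}{Lemma}
Let $E$ be an $S$-module over $k$ and $\tau:S'\to E_K$ an $S$-homomorphism. Suppose that $\tau(z)$ is algebraic over $k(z)$ for a generic point $z$ of $\eps S'$. Then there are $k$-linear maps $\hat\tau:L_\alpha\to E_\alpha$, $\alpha\ne0$, whose extensions to $K$ agree with $\tau$ on $S'_\alpha$.
\end{stmt}

\pf Let $Z$ be the graph of $\tau$ on $\eps S'$. Let $Y\subseteq\Phi\oplus\eps E$ be the smallest closed set defined over $k$ that contains $Z$. It is irreducible, of dimension at most $\dim\Phi$. The points $P_1,P_2\in Z$ above $z_1,z_2$ therefore form a generic point of $Y\times Y$. As $aP_1+bP_2\in Y$ for all $a,b\in k$, the set $Y$ is a linear subspace. It projects onto $\Phi$, so it is a graph.

Like $Z$, the space $Y$ is stable under $\eps\gu\eps$. Hence $\eps(\gu Y\cap E)=0$, and $\gu Y\cap E$ has weight zero. So $(\gu Y)_\alpha$ is the graph of a map on $L_\alpha$. It contains the graph of $\tau$ on $S'_\alpha$.

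\subsubsection{}\label{global}
\begin{stmt}{Proposition}
Let $X$ be a composition factor of the $S'$-module $L_K$. Suppose that, as an $S$-module, $X$ has exactly one non-trivial composition factor $V$ and at most one trivial one. Then the image of $S'$ lies in a restricted subalgebra $\g\subseteq\gl(X)$, containing the scalars, such that $\g/K\simeq G_K$ compatibly with $S'\subseteq G_K$.
\end{stmt}

\pf Let $\rho$ be the action. There are finitely many $S$-submodules in $X$, and none of the proper non-zero ones is stable under both $z_1$ and $z_2$. So $X$ is irreducible under $\langle S,z\rangle_p$ for general $z\in\eps S'$, and also for $z=az_1+bz_2$ with general $a,b\in k$. For such $z$ it is a composition factor of $L_K$, so it is defined over $\overline{k(z)}$.

We first show that \ref{linear} applies to $\rho$. If $X=V$, then the $S$-module $X$ is defined over $k$. This also holds if $X$ is a non-split extension. Indeed, its class in the projective space of extensions is algebraic over each of two algebraically independent fields $k(az_1+bz_2)$. In both cases $\End_S(X)=K$, so $\rho(z)$ is algebraic over $k(z)$.

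Suppose now that $X=V\oplus k$. The component $\sigma(z)\in\gl(V)$ of $\rho(z)$ is independent of choices, so \ref{linear} applies to $\sigma$. For $z\in\eps S'$ the two off-diagonal components are $f(z)v$ and $g(z)\phi$. Here $v$ and $\phi$ span $\eps V$ and $\eps V^*$, and $f,g$ are non-zero linear forms.

Choose independent $\alpha,\beta$ with $V_\alpha\neq0\ne(V^*)_\beta$. Choose $u,u'\in\gu$ which map every module into weights $\alpha,\beta$ respectively, with $uv\ne0\ne u'\phi$. For $z,z'\in\eps S'$,
$$\sigma([uz,u'z'])-[\sigma(uz),\sigma(u'z')]=f(z)g(z')\,uv\otimes u'\phi-f(z')g(z)\,u'v\otimes u\phi .$$
The two tensors lie in different blocks of $\gl(V)$. So $f(z)g(z')=F(z,z')$, for a non-zero bilinear form $F$ on $\Phi$ defined over $k$. We obtain the polynomial identity
$$F(z_1,z_2)F(z_2,z_1)=F(z_1,z_1)F(z_2,z_2).$$
By unique factorization, $F(z,z')=l(z)l'(z')$ with $l,l'$ defined over $k$. After rescaling the summand $k$, we have $f=l$ and $g=l'$. So \ref{linear} applies to $\rho$ in this case too.

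Let $\hat\rho$ be the resulting map on root spaces. Suppose $\alpha,\beta,\alpha+\beta\neq0$. The identity $\hat\rho[a,b]=[\hat\rho a,\hat\rho b]$ holds for $a=uz_1\in L_\alpha$ and $b=u'z_2\in L_\beta$, where $u,u'\in\gu$. By genericity and bilinearity it holds for all $a\in L_\alpha$, $b\in L_\beta$. For $a\in L_\alpha$ and $a'\in L_{-\alpha}$, the Jacobi identity then gives
$$[[\hat\rho a,\hat\rho a'],\hat\rho b]=\hat\rho[[a,a'],b]$$
if $\beta\notin\FF_p\alpha$. By \ref{ideal}(1), this extends to all $\beta\ne0$.

So the graph of $\hat\rho$ generates a Lie algebra whose root spaces are the graphs themselves. The kernel of its projection onto $L$ commutes with the image of $\hat\rho$. That image acts irreducibly, so the kernel consists of scalars. We get an embedding $L_K\to\gl(X)/K$.

Let $\g/K$ be the $p$-envelope of its image. An element of $\g$ centralizing $L_K$ modulo scalars commutes with all $[\hat\rho a,\hat\rho b]$. By \ref{ideal}(1) it commutes with the image of $\hat\rho$, so it is scalar. Hence $\g/K\simeq G_K$.

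\section{Root spaces and projective representations}

In this section $\g\subseteq\gl(X)$ is irreducible and restricted, contains the scalars, and satisfies $\g/k=G$. We fix a splitting $\hat T=T\oplus k$ of the preimage of $T$, and put $m_\beta=\dim X_\beta$. For $\alpha\neq0$ we have $\dim\g_\alpha=\dim L_\alpha$. These numbers are constant on $\cX(\g)$, so we may estimate them at its generic point.

\subsection{A triangular estimate}

\subsubsection{}\label{triang}
\begin{stmt}{Lemma}
Let $\alpha\ne0$, and let $X'$ be the sum of the weight spaces over a union of cosets of $\FF_p\alpha$. Let $v_1,\dots,v_s\in X'$ have weights $\beta_1,\dots,\beta_s$. Suppose that every element of $\hat T\cap\langle\g_\alpha,\g_{-\alpha}\rangle_p$ killing all $v_j$ kills $X'$. Then
$$\sum_{i\in\FF_p^\times}\dim(\g_{i\alpha}|_{X'})\le\sum_{\{\beta,\gamma\}}m_\beta m_\gamma+\sum_{j=1}^s\sum_{i\in\FF_p^\times}m_{\beta_j+i\alpha},$$
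where $\{\beta,\gamma\}$ runs over the pairs of distinct weights of $X'$ lying in the same coset.
\end{stmt}

\pf The annihilator $Q$ of the $v_j$ in $\langle\g_\alpha,\g_{-\alpha}\rangle_p$ is $\hat T$-stable. Its weight vectors act nilpotently on $X'$. So $Q$ is strictly triangular in some basis of weight vectors of $X'$, which gives the first sum. The second sum bounds the codimensions of the $Q_{i\alpha}$ in the $\g_{i\alpha}$.

\subsubsection{\bf Remark}\label{cost}
Let $m=\max_{\beta\ne0}m_\beta$. A vector of weight outside $\FF_p\alpha$ contributes at most $(p-1)m$ to the second sum. The same holds for a vector of weight $0$, and for a vector of weight $\alpha$ if $m_0=0$. If $p=2$, then by \ref{refl} the torus in the lemma has dimension at most $\dim C_\alpha+1$ and acts by a scalar on each coset. So we can take $s\le\dim C_\alpha+1$, with each vector contributing at most $m$.

\subsection{Horizontal ideals}

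\subsubsection{}\label{horiz}
Let $F$ be the function field of $\cX(\g)$. We take weight spaces with respect to the generic embedding $\varphi$, which is defined over $F$. By \ref{tori}, each $x\in\g$ gives a derivation $\partial_x$ of $F$ with $\partial_x\varphi=-[x,\varphi]$. So the operator $\nabla_x=\partial_x+x$ on $X_F$ commutes with $\varphi(\hat T)$.

Call an $F$-subspace of $\End(X_F)$ \emph{horizontal} if it is normalized by all $\nabla_x$. The weight spaces of $\g_F$ are horizontal, and so are the annihilators in them of weight spaces of $X_F$. Sums, intersections, products and brackets of horizontal spaces are horizontal.

Call $c\in\g_F$ a \emph{sandwich} if $c^2=0$ and $c\,\g_F\,c=0$ in $\End(X_F)$.

\begin{stmt}{Lemma}
A horizontal subspace $E\subseteq\g_F$ consisting of sandwiches is zero.
\end{stmt}

\pf Let $\bar E\subseteq\g$ be the smallest subspace with $E\subseteq\bar E_F$. It is an ideal, because $[x,e]=[\nabla_x,e]-\partial_xe$. It is spanned by values of elements of $E$ at points of $\cX(\g)$, and these are sandwiches. The bracket of two sandwiches $a,b$ is a sandwich, since $abxab=ab[x,a]b+abaxb=0$. By Jacobson's theorem $\bar E$ is a nil ideal, so it is zero.

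\subsubsection{}\label{support}
Let $\Lambda'\subseteq\Lambda$ be a hyperplane. It defines gradings $X_F=\bigoplus X^j$ and $\g_F=\bigoplus\g^j$ by $\Lambda/\Lambda'=\FF_p$.

\begin{stmt}{Proposition}
Let $I$ be a horizontal nil ideal of $\g^0$ which kills all $X^j$ but one. Then $I=0$.
\end{stmt}

\pf Suppose not, and let $X^i$ be the piece on which $I$ acts. Let $J=I^n$ be the last non-zero associative power of $I$. Then $[\g^0,J]\subseteq J$ and $IJ=JI=0$. Using the grading for the other degrees, we get $J\g_FI=0$. So the horizontal space $E'=\g_F\cap J\End(X_F)J$ consists of sandwiches, and is zero. The same argument applied to $I$ shows that $n\geq2$.

Let $j\ne0$, $x\in\g^j$, $y\in\g^{-j}$, $z\in I$ and $a\in J$. Then $axyz=a[x,[y,z]]\in J\g^0$. Since $n\ge2$, this gives $J\g^j\g_FJ=0$. Similarly $J\g_F\g^jJ=0$.

Let $E_j$ be the span of the elements
$$[z_1,[\dots,[z_n,x]\dots]]=z_1\cdots z_nx\pm xz_n\cdots z_1\qquad(z_l\in I,\ x\in\g^j).$$
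By irreducibility, $X^i=\sum_{j\ne0}\g^jX^{i-j}$. Hence some $E_j$ is non-zero. It is horizontal and lies in $J\g^j+\g^jJ$. For $c\in E_j$ and $y\in\g_F$, the relations above give $c^2=0$ and $cyc\in J\g^jy\,\g^jJ$.

If $p=3$, then $cyc=[c,[c,y]]\in E'=0$. If $p=2$, only the degree zero part of $y$ contributes. That part normalizes $\g^jJ$, so again $cyc=0$. This contradicts Lemma \ref{horiz}.

\subsubsection{}\label{nilp}
\begin{stmt}{Lemma}
Let $Y$ be an irreducible module for a Lie algebra $\gh\subseteq\gl(Y)$ over a field of characteristic $2$. Every nilpotent ideal $I$ of $\gh$ satisfies $\dim I<2\dim Y$.
\end{stmt}

\pf Replace the field by the centre of $\End_\gh(Y)$, and then by its algebraic closure. Then $Y$ becomes a multiple of an irreducible module. So we may assume that the field is algebraically closed, that $\gh$ is restricted, and that $I$ contains the scalars. We argue by induction on $\dim Y$.

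Suppose that the centre $A$ of $I$ is not scalar. Let $\chi$ be an eigenvalue of $A$, let $Y_0$ be its eigenspace, and put $\gh_0=\{x\mid\chi([x,A])=0\}\supseteq I$. By Blattner's theorem \cite[Section 5.7]{SF}, $Y_0$ is irreducible under $\gh_0$ and $Y=u(\gh)\otimes_{u(\gh_0)}Y_0$. Here $d=\operatorname{codim}\gh_0\geq1$. Let $\bar I$ be the image of $I$ in $\gl(Y_0)$. The natural map $I\to\Hom_{u(\gh_0)}(u(\gh),\bar I)$ is injective, since its kernel is an ideal killing $Y_0$. So
$$\dim I\le2^d(2\dim Y_0-1)\le2\dim Y-2.$$

Suppose that the centre of $I$ is scalar and that $I$ is not. Every non-zero ideal of $I$ meets the centre, so $I$ is faithful on each of its composition factors in $Y$. We may thus assume $I=\gh$. The centralizer of a non-scalar element of the second centre is an ideal of codimension one, with non-scalar centre. The previous case gives $\dim I\le2\dim Y-1$.

\subsubsection{}\label{kernel}
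\begin{stmt}{Corollary}
Let $p=2$, and suppose that the weights of $X^0$ span $\Lambda'$ affinely. Then the kernel $I$ of $\g^0$ on $X^0$ satisfies $\dim I<2\dim X^1$.
\end{stmt}

\pf The torus $\varphi(\hat T)_F\cap I$ acts on $X^1$ by scalars, so $I$ is a nilpotent Lie algebra. View $X^1$ as a finite-dimensional space over the subfield of squares of $F$. The operators in $F$ and $\g^0$, together with the $\nabla_x$, generate a Lie algebra over this subfield, in which $I$ is an ideal. The kernel of $I$ on the composition factors of $X^1$ is a horizontal nil ideal of $\g^0$. It is zero by \ref{support}. Now apply \ref{nilp} to each composition factor.

\section{Generators in the general case}

By \ref{caseR}, we may assume that some $C_\alpha$ is non-zero. Let $W_1$ be the group generated by the transvections $\beta\mapsto\beta+\beta(\tau)\alpha$, for $\tau\in C_\alpha$ toral. It is irreducible, by \ref{mcl}.

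\subsection{The initial subalgebra}

\subsubsection{}\label{init}
If $W_1=SL(\Lambda)$, then $C_\alpha=\ker\alpha$ for all $\alpha\ne0$, by $W$-equivariance. We choose any basis $\alpha_1,\dots,\alpha_r$ of $\Lambda$.

Otherwise each non-zero $C_\alpha$ is spanned by $\omega(\alpha,\cdot)$. We choose a basis of roots with $C_{\alpha_i}\neq0$ satisfying two conditions. Each $\alpha_i$, $i>1$, is non-orthogonal to an earlier one, and $\alpha_1,\dots,\alpha_{2j}$ span a non-degenerate space for every $j$. To pass from $2j$ to $2j+2$, use irreducibility to find such a root that is neither in the previous span nor orthogonal to it. Then choose one that is not orthogonal to the radical of the new span.

Let $\Pi$ be this basis, and let $W_\Pi$ be generated by the transvections attached to the $C_{\alpha_i}$. This group is irreducible. We enlarge the list in two cases.
\begin{itemize}
\item If $W_1=Sp_4(\FF_2)$ and $W_\Pi=S_5$, we add a fifth root, so that $W_\Pi=W_1$.
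\item If $p=2$ and $r=3$, we add $\alpha_4=\alpha_1$.
\end{itemize}
Choose general $x_i\in L_{\alpha_i}$, and let $S_0$ be the restricted algebra they generate. It contains $T$.

In any $S_0$-module, $x_i$ maps the weight space $\beta$ bijectively to the weight space $\beta+\alpha_i$ whenever $\beta(C_{\alpha_i})\ne0$. So the multiplicity of a weight depends only on its $W_\Pi$-orbit $O$; we denote it by $m_O$. If $W_\Pi$ is transitive on $\Lambda\smallsetminus\{0\}$, we write $m$ for the multiplicity of the non-zero weights. The assumption of \ref{round} holds for all subalgebras containing $S_0$.

A restricted cocycle of a torus is a coboundary. A cocycle vanishing on $T$ sends $x_i$ into $V_{\alpha_i}$. Hence, for every $S_0$-module $V$,
\begin{equation}\label{b0}
b_{S_0}(V)\ge\dim V+m_0-\sum_i m_{\alpha_i}.
\end{equation}

\subsubsection{}\label{adm}
\begin{stmt}{Lemma}
The algebra $S_0$ is admissible.
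\end{stmt}

\pf Put $S_i=\langle x_1,\dots,x_i\rangle_p$; the algebra $S_2$ is admissible. For $i\ge2$ take weights with respect to $T_i=\sum_{l\le i}C_{\alpha_l}\subseteq S_i$. By \ref{absorb} and the argument for \eqref{b0}, we can pass to $S_{i+1}$ if
$$\sum_{l\le i+1}\dim V_{\alpha_l}\le\dim V$$
for all $S_i$-modules $V$. This is clear if $T_i=T$ and the $\alpha_l$ are distinct. For $p=2$, $r=3$ and $i\ge3$ we have $\dim V\ge7m$, so the inequality holds as long as there are at most seven vectors.

It remains to treat the symplectic case with $i<r$. The weights $\alpha_1,\dots,\alpha_i$ and $\alpha_1+\alpha_2$ of $T_i$ have the same multiplicity. If $i$ is even, they are $i+1$ distinct weights, which suffices. If $i$ is odd, there are at least $i$ distinct ones. In that case $\alpha_{i+1}$ differs from all of them, as it is not orthogonal to the radical of the span of $\alpha_1,\dots,\alpha_i$.

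\subsubsection{}\label{kappa}
Define an additive function on $S_0$-modules by
$$\kappa=\begin{cases}
m_0+\sum_{O\neq\{0\}}\big(|O|-|O\cap\Pi|-4\big)m_O&\text{if $p=3$ or $r\ge4$},\\
m_0+m&\text{if $p=2$, $r=3$},\\
m_0&\text{if $p=2$, $r=2$}.
\end{cases}$$
The coefficients are non-negative, by \ref{mcl}. Consider the following hypothesis.

\smallskip\noindent
{\bf (H)} Every non-trivial composition factor $V$ of the $S_0$-module $L$ satisfies $b_{S_0}(V)\ge4+\kappa(V)$. If $p=r=2$, it also satisfies $m_0\ge1$.
\smallskip

By \eqref{b0}, (H) holds if $p=3$ or $r\ge4$.

\subsection{A bound on the root spaces}

\subsubsection{}\label{bound}
\begin{stmt}{Proposition}
Let $\g\subseteq\gl(X)$ be as in Section 3, and suppose that the action of $T$ extends to $S_0$, compatibly with $\g/k=G$. If $p=r=2$, assume $m_0\ge1$. Then there is a weight $\alpha\ne0$ of $X$ with
$$\dim L_\alpha<(5+\kappa(X))\,m_\alpha.$$
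\end{stmt}

\pf If $W_\Pi$ is transitive, all root spaces of $L$ have the same dimension. We distinguish five cases.

\smallskip\noindent{\bf (a) $p=3$, $r\ge3$.} Apply \ref{triang} to $X$, with $r+1$ affinely independent weights outside $\FF_3\alpha$. This gives
$$2\dim L_\alpha\le(3^r-2)m^2+2mm_0+2(r+1)m.$$
Here $\kappa=m_0+(3^r-r-5)m$. The claim follows from $2r-8<(3^r-2r-8)m$.

\smallskip\noindent{\bf (b) $p=3$, $r=2$.} Take $\Lambda'=\FF_3\alpha$. The torus $\hat T$ is faithful on $X^0\oplus X^1$. So the kernel of $\g^0$ on this space is nil, and it is zero by \ref{support}. Apply \ref{triang} to $X^0\oplus X^1$, with two weights of $X^1$ and one of $X^0$. We get
$$2\dim L_\alpha\le4m^2+2mm_0+6m,$$
while $\kappa=m_0+2m$.

\smallskip\noindent{\bf (c) $p=2$, $W_\Pi$ transitive.} Take any hyperplane $\Lambda'$, and let $I$ be the kernel of $\g^0$ on $X^0$. By \ref{kernel}, $\dim I<2^rm$. So some $\alpha\in\Lambda'\smallsetminus\{0\}$ has $\dim I_\alpha<2^rm/(2^{r-1}-1)$. Lemma \ref{triang} applies to $X^0$ with $s\le r-1$. Hence
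$$\frac{\dim L_\alpha}{m}<m_0+(2^{r-2}-1)m+r-1+\frac{2^r}{2^{r-1}-1}.$$
The right side is $m_0+5$ for $r=2$, and $m_0+m+14/3$ for $r=3$. For $r\ge4$ we have $\kappa\ge m_0+(2^r-r-6)m$, and the claim follows from $r-3\le(3\cdot2^{r-2}-r-5)m$.

\smallskip\noindent{\bf (d) $p=2$, $W_\Pi$ intransitive, $r\ge6$.} Choose $\alpha\ne0$ with $m=m_\alpha$ maximal, and put $u=\sum_{\beta\ne0}m_\beta$. By \ref{triang} and \ref{cost},
$$\dim L_\alpha\le m\big(m_0+(u-m)/2+2\big).$$
By \ref{mcl}, every orbit satisfies $|O|-|O\cap\Pi|-4\ge|O|/2$. The only possible exception is one orbit of size $7$, which falls short by $1/2$. So $\kappa\ge m_0+(u-m)/2$.

\smallskip\noindent{\bf (e) $p=2$, $r=4$, $W_1=W_\Pi=S_5$.} Identify $\Lambda$ with the group of even subsets of $\{1,\dots,5\}$. Let $a$ and $a'$ be the multiplicities in $X$ of the $2$-subsets and the $4$-subsets. Then $\kappa=m_0+2a+a'$. Put $\gamma=\{1,2,3,4\}$, so that $C_\gamma=0$. If $a=0$, then \ref{triang} gives $\dim L_\gamma\le a'(m_0+1)$.

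Let $a>0$. Take for $\Lambda'$ the group of even subsets of $\gamma$, and let $I$ be the kernel of $\g^0$ on $X^0$. The six $2$-subsets of $\gamma$ span $\Lambda'$ affinely. So the torus of $I$ is spanned by $\omega(\gamma,\cdot)$, and meets the preimage of each $T_\mu=C_\mu$ trivially. Hence each $I\cap\langle\g_\mu\rangle_p\cap\g_0$ is a nil ideal of $\g_0$. It follows that $\sum_{\mu\ne0}(I_\mu+[I_\mu,\g_\mu])$ is a horizontal nil ideal of $\g^0$. By \ref{support} it is zero.

Thus $\g_\alpha$ is faithful on $X^0$ for $\alpha=\{1,2\}$. Apply \ref{triang} with the cosets of $0$ and $\{1,3\}$. It gives $\dim L_\alpha\le a(m_0+2a+a'+2)$.

\subsection{The induction}

\subsubsection{}\label{main}
\begin{stmt}{Theorem}
If {\rm(H)} holds, then $L$ is generated by $2$ elements.
\end{stmt}

\pf For a restricted subalgebra $S$ and an irreducible $S$-module $V$, let $c_S(V)$ be the multiplicity of $V$ in $G/S$. We consider admissible algebras $S\supseteq S_0$, generated by root vectors, such that
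\begin{equation}\label{inv}
b_S(V)\ge\min\{c_S(V),\,4+\kappa(V)\}\quad\text{for all non-trivial irreducible }V.
\end{equation}
The algebra $S_0$ is one of them. Given such an $S\ne G$, form $S'$ as in \ref{round}, extending the ground field. Then $\dim S'>\dim S$, because $\gu\Phi$ contains all root spaces. So it suffices to show that $S'$ is admissible and satisfies \eqref{inv}.

Apply \ref{absorb} with $N=\gu z_1+\gu z_2$. We have $h(k)=0$, and $h(V)\le\min\{2,c_S(V)\}\le b_S(V)$ for $V$ non-trivial. So $S'$ is admissible.

Let $X$ be a non-trivial irreducible $S'$-module. We may assume $c_{S'}(X)>0$, so that $X$ is a composition factor of $L$. Let $V_1,\dots,V_n$ be its non-trivial $S$-composition factors, and let $a$ be the number of trivial ones. Then
$$b_{S'}(X)\ge2a+\sum_i\big(b_S(V_i)-h(V_i)\big),\qquad c_{S'}(X)\le c_S(V_i)-h(V_i)\ \text{ for each }i.$$
If $b_S(V_i)\ge c_S(V_i)$ for some $i$, then $b_{S'}(X)\ge c_{S'}(X)$.

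Otherwise $b_S(V_i)\ge4+\kappa(V_i)$ for all $i$. Since $\kappa(k)=1$, we get $b_{S'}(X)\ge\kappa(X)+2n+a$. This proves \eqref{inv} unless $n=1$ and $a\le1$.

In that last case \ref{global} and \ref{bound} apply. As $V_1$ and $X$ have the same non-zero weight spaces,
$$c_S(V_1)\le\lfloor\dim L_\alpha/\dim X_\alpha\rfloor\le4+\kappa(X).$$
Therefore $b_{S'}(X)\ge4+\kappa(X)-h(V_1)\ge c_{S'}(X)$, as required.

\section{Ranks two and three in characteristic two}

Here $p=2$ and $r\in\{2,3\}$. Then $W_\Pi=SL(\Lambda)$ and $T_\alpha=C_\alpha=\ker\alpha$. By \eqref{b0}, the inequality in (H) holds when $m+m_0\ge4$ if $r=2$, and when $2m+m_0\ge4$ if $r=3$.

\subsection{Small modules}

\subsubsection{}\label{small}
\begin{stmt}{Lemma}
No irreducible $S_0$-module $X$ has $(m,m_0)=(1,1)$. If $r=2$, none has $(m,m_0)=(1,2)$ or $(2,1)$.
\end{stmt}

\pf Let $\gs$ be the image of $S_0$ in $\gl(X)$. For every torus in $\cX(S_0)\subseteq\cX(G)$, the algebra generated by $\gs_\alpha$ is nil on $X_0\oplus X_\alpha$. We work at a general point of $\cX(S_0)$. There all ranks are invariant under $W(S_0)=SL(\Lambda)$, by \ref{switch}. By irreducibility, $\gs_\alpha X_0$ and $\gs_\alpha X_\alpha$ are both non-zero. This excludes $(1,1)$.

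Let $r=2$, with roots $\alpha,\beta,\gamma$. We shall prove that $\gs_\alpha$ is a line $kx$ in both remaining cases. This gives a contradiction, as follows. The element $x^2+(x^2)_s$ then commutes with all root vectors. These generate $\gs$, which has no non-zero nilpotent quotient. So this element is a nilpotent scalar, and $x^2=0$ on $X_0\oplus X_\alpha$. But $x$ maps each of $X_0,X_\alpha$ non-trivially to the other, and one of them is a line.

\smallskip\noindent{\bf Case $(1,2)$.} The space $P_\alpha=\gs_\alpha X_\alpha\subseteq X_0$ is killed by $\gs_\alpha$, so it is a line. By irreducibility and symmetry the three lines $P_\alpha,P_\beta,P_\gamma$ are distinct.

Let $x\in\gs_\alpha$ kill $X_\alpha$, and let $y\in\gs_\beta$ not kill $X_\beta$. Then $[x,y]X_\gamma=yxX_\gamma\subseteq P_\beta\cap P_\gamma=0$. So $xX_\gamma=0$, and likewise $xX_\beta=0$. The same reasoning applies to $[x,y]\in\gs_\gamma$, and gives $0=[x,y]X_\beta=xP_\beta$. Hence $x=0$, and $\dim\gs_\alpha=1$.

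\smallskip\noindent{\bf Case $(2,1)$.} Let $X_0=kv_0$. The space $P_\alpha=\gs_\alpha v_0$ is killed by $\gs_\alpha$, so it is a line $kp_\alpha$. By semicontinuity, $\dim\gs v\le3$ for the zero weight vector $v$ of any torus in $\cX(S_0)$. The sum of the three lines is not a submodule. So, by symmetry, $\gs_\beta P_\alpha\not\subseteq P_\gamma$ for every ordering of the roots.

Let $A_\alpha$ be the annihilator of $v_0$ in $\gs_\alpha$, and let $z\in A_\alpha$. Since $zyv_0=[z,y]v_0$, the element $z$ preserves $P_\beta\oplus P_\gamma$. Suppose that it acts non-trivially there. Switching by $z$ gives a torus which still kills $v_0$, and has a weight vector $ap_\beta+bp_\gamma$ with $ab\ne0$. This vector is $y'v_0$ for a root vector $y'$ of the new torus. Switching by $y'$ gives a torus with zero weight vector $v=v_0+ap_\beta+bp_\gamma$.

Now $\gs v$ contains $Tv=P_\beta\oplus P_\gamma$. It also contains a vector of $X_\alpha\smallsetminus P_\alpha$, coming from $\gs_\beta v$, and a vector whose $X_\gamma$-component is outside $P_\gamma$, coming from $\gs_\alpha v$. So $\dim\gs v\ge4$, a contradiction.

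Thus $A_\alpha$ kills all three lines, and $[A_\alpha,\gs_\beta]\subseteq A_\gamma$. For $y\in\gs_\beta$ we get $zyp_\alpha=[z,y]p_\alpha=0$. So $z$ kills $X_\gamma$, and likewise $X_\beta$. Applying this to $[z,y]$ gives $yzX_\alpha=0$ for all $y$, so $zX_\alpha=0$. Hence $A_\alpha=0$ and $\dim\gs_\alpha=1$.

\subsubsection{}\label{comp}
So if (H) fails, $L$ has an $S_0$-composition factor $X$ with $m_0=0$, and with $m=1$ if $r=3$. The existence of a subquotient with given weight multiplicities is a closed condition on the torus and the $x_i$. We may therefore assume that such a subquotient exists for all choices of the $x_i$ and, by $W$-symmetry, for every basis of $\Lambda$.

For a root vector $x$ put $q_\beta(x)=\beta(x^{[2]})$. Some $2^e$-th power of this function is a polynomial. Let $\alpha,\beta$ be independent, $x\in L_\alpha$ and $y\in L_\beta$. Since $X_0=0$, the operator $[x,y]^2$ acts on $X_\alpha$ as $yx^2y$. Taking determinants gives
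\begin{equation}\label{law}
q_\alpha([x,y])=\zeta\,q_\beta(x)\,q_\alpha(y),
\end{equation}
where $\zeta$ is a root of unity independent of $x,y$.

We shall use Hurwitz's theorem in the following form \cite[Chapter 1]{SV}. A unital composition algebra over $k$ with non-degenerate polar form has dimension $2$, $4$ or $8$, and is determined by its dimension. It is generated as a unital algebra by $1$, $2$ or $3$ general elements respectively. In dimension $8$, left multiplication by a non-zero isotropic element has a $4$-dimensional kernel, which determines that element up to a scalar.

\subsection{Rank two}

\subsubsection{}\label{rank2}
\begin{stmt}{Proposition}
Suppose that $r=2$ and that \eqref{law} holds. Then $L$ is generated by $3$ elements. If it is not generated by $2$ elements, it has dimension $14$ or $26$ and is determined by its dimension.
\end{stmt}

\pf Write $L_1,L_2,L_3$ for the root spaces. Let $t_i$ be the non-zero toral element killing the $i$-th root, so that $t_1+t_2+t_3=0$. For $x\in L_i$ we have $(x^{[2]})_s=q(x)t_i$, where $q$ denotes the function of \eqref{law}.

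If $q(y)\ne0$, then $\ad y$ is a bijective similarity between the two other root spaces. So \ref{ideal}(2) applies to any family of subspaces $Z_i\subseteq L_i$ defined from $q$ in a way which is invariant under similarities.

\smallskip\noindent{\bf Step 1: $q$ is a quadratic form.} Let $Z_i$ be the subspace of those $a$ for which $q(x+a)+q(x)+q(a)$ is linear in $x$. Let $U$ be a composition factor of $L_2\oplus L_3$ under $T+\langle L_1\rangle_p$. The image of $\langle L_1\rangle_p$ in $\gl(U)$ is nilpotent, since its torus is central. Consider the last term of its lower central series which has a non-zero weight. Choose $a\in L_1$ with non-zero image in this term.

For $x\in L_1$, the operators $[a,x]$ and $a^2$ commute with $L_1$ and $T$ on $U$, so they are scalars. Hence $q(x+a)=q(x)+[a,x]+q(a)$, and $a\in Z_1$. By \ref{ideal}(2), $Z_i=L_i$.

Let $B$ be the polar form of $q$. Apply \ref{ideal}(2) to the radical of $B$ and to its subspace of isotropic vectors. Either $\dim L_i=1$, and $L$ is generated by $x_1,x_2$; or $B$ is non-degenerate. Assume the latter. Then $n=\dim L_i\in\{2,4,8\}$, by Hurwitz's theorem.

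\smallskip\noindent{\bf Step 2: $B(hx,x)=0$ for $h\in G_0$ and $x\in L_i$.} Take $i=1$. The greatest common divisor of the minors of size $n/2+1$ of $\ad x:L_2\to L_3$ is $q(x)$. Since $h$ is a derivation, it preserves the span of these minors. Hence $B(hx,x)=\lambda q(x)$ for some $\lambda$. Polarizing gives $h+h^*=\lambda$ on $L_1$. Now $h$ has a single eigenvalue $\chi$ there, so $\lambda=2\chi=0$.

\smallskip\noindent{\bf Step 3: $x^{[2]}$ centralizes $L_1$ for $x\in L_1$.} First let $x\neq0$ be isotropic, and put $\nu=x^{[2]}$. On $L_1$ this operator is nilpotent, alternating, and kills $x$. We claim that $\nu(x^\perp)\subseteq kx$. This is clear for $n=2$. For $n=4$, the induced alternating operator on the plane $x^\perp/kx$ is scalar and nilpotent, hence zero.

For $n=8$, the space $M=[x,L_2]$ equals $M^\perp$ and contains $\nu L_3$. As $\nu$ is self-adjoint, $\nu M=0$. Let $c\in x^\perp$, and let $y\in L_2$ satisfy $[x,y]=0$. Polarizing \eqref{law} gives $[c,y]\in M^\perp=M$. So
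$$[\nu c,y]=\nu[c,y]+[c,\nu y]=0.$$
Thus $\ad\nu c$ kills the kernel of $\ad x$ on $L_2$, and $\nu c\in kx$. The claim is proved.

Now $\nu c=[[x,c],x]$, and $[x,c]$ acts nilpotently on $L_1$. So $\nu(x^\perp)=0$. An alternating form of rank at most one vanishes, so $\nu L_1=0$. The quadratic map $x\mapsto\ad x^{[2]}|_{L_1}$ thus vanishes on the quadric $q=0$, and equals $q(x)\nu_0$ for a fixed $\nu_0$. Finally $[x^{[2]},x]=0$ gives $\nu_0=0$.

\smallskip\noindent{\bf Step 4: the structure of $L$.} By Step 3, the restricted ideals $H_i=\langle L_i\rangle_p\cap G_0$ of $G_0$ are abelian. Their pairwise intersections are nil. So taking semisimple parts is additive on $\sum H_i$, and $[x,x']_s=B(x,x')t_i$ for $x,x'\in L_i$. The Jacobi identity now gives
$$B(x,[y,z])=B(y,[z,x])=B(z,[x,y])\qquad(x\in L_1,\ y\in L_2,\ z\in L_3).$$
So $\ad x:L_3\to L_2$ is adjoint to the similarity $\ad x:L_2\to L_3$. Hence $(\ad x)^2$ is the scalar $q(x)$ on $L_2\oplus L_3$. This gives $\zeta=1$ and $x^{[2]}=q(x)t_1$.

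Thus $L=T\oplus L_1\oplus L_2\oplus L_3$ has dimension $3n+2$. Its bracket is determined by the composition $L_1\times L_2\to L_3$. Choose $e_1\in L_1$ and $e_2\in L_2$ with $q(e_i)=1$. Then $a\cdot b=[[e_2,a],[e_1,b]]$ makes $L_3$ a unital composition algebra. So $L$ is determined by $n$.

Let $y\in T$ separate the weights, and let $c_i\in L_i$ be general. The subalgebra generated by $y$ and $e_1+e_2+c_3$ contains $e_1,e_2,c_3$. It meets $L_3$ in a unital subalgebra, so it is $L$ if $n=2$. For every $n$, adding the third generator $c_1+c_2$ gives $L$.

\subsection{Rank three}

\subsubsection{}\label{rank3}
\begin{stmt}{Proposition}
If $r=3$, then $L$ is generated by $2$ elements.
\end{stmt}

\pf By \ref{main} we may assume that we are in the situation of \ref{comp}, with $m=1$. Write $\alpha,\beta,\gamma$ for the basis, so that $x_1,x_4\in L_\alpha$ and $x_2\in L_\beta$.

For $\mu\notin\FF_2\alpha$ and $x$ in the span of $x_1,x_4$, the value $q_\mu(x)$ is the product of the two entries of $x$ on $X_\mu\oplus X_{\mu+\alpha}$. So $q_\mu$ is a quadratic form on a general plane of $L_\alpha$. It is then a quadratic form on $L_\alpha$. Indeed, if $q_\mu^{2^e}$ is a polynomial and $e>0$, its differential vanishes, so it is a square.

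Let $Z_\alpha$ be the space of $x\in L_\alpha$ with $q_\mu(x'+x)=q_\mu(x')$ for all $\mu$ and $x'$. Take $x_1,x_2,x_3$ general and $x_4=x\in Z_\alpha$. The product of the two entries of $x_1+sx$ on $X_\mu\oplus X_{\mu+\alpha}$ is non-zero and independent of $s$. So $x$ acts on $X$ as zero. Hence
$$q_\mu([x_1,x_2]+[x,x_2])=q_\mu([x_1,x_2])\quad\text{for all }\mu.$$
Since $\ad x_2:L_\alpha\to L_{\alpha+\beta}$ is bijective, $[x,x_2]\in Z_{\alpha+\beta}$. By symmetry and \ref{ideal}(2), $Z_\alpha=0$.

By \eqref{law}, the bracket with $x_1$ and $x_2$ makes $L_\alpha$ a unital composition algebra for $q_\beta$, after rescaling. This is meant modulo the isotropic vectors in the radical of the polar form. The quotient has dimension $n\in\{1,2,4,8\}$; here $n=1$ if the polar form is degenerate on it. The same number occurs for $q_\gamma$. As $q_{\beta+\gamma}=q_\beta+q_\gamma$ and $Z_\alpha=0$, we get $\dim L_\alpha\le2n$.

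If $n\le2$, put $S=S_0$. Every non-trivial irreducible $S$-module $V$ has $b_S(V)\ge3m$ by \eqref{b0}, and $c_S(V)\le3$.

If $n\ge4$, obtain $S$ from $S_0$ by adding two more general vectors of $L_\alpha$. It is admissible, by the proof of \ref{adm}, and $b_S(V)\ge m$. The space $S_\alpha$ maps onto the composition algebra, so $q_\beta$ is irreducible of rank $n$ on it. For $x\in S_\alpha$, the determinant of $x:V_\beta\to V_{\alpha+\beta}$ has degree $m$ and divides $q_\beta^m$. So $m$ is even, and $m=2$ forces $n\le4$. Hence $m\ge n/2$, and $c_S(V)\le n/m\le2\le b_S(V)$.

In both cases apply \ref{absorb} to the submodule $N$ generated by all root spaces. We have $h(k)=0$ and $h(V)\le c_S(V)\le b_S(V)$. So $G$ is admissible.

\subsection{Conclusion}\label{end}

\subsubsection{\bf Proof of Theorem A}
For $p=0$ and $p>3$ the theorem is in \cite{Ku,Bo}.

Let $p=3$. If the absolute toral rank is at least $2$, apply \ref{caseR} and \ref{main}. Otherwise $L$ is $\fsl_2$ or $\psl_3$, by \ref{skr}. The first has two generators, and the second needs exactly three \cite{CJZ}.

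Let $p=2$. By \ref{skr}, \ref{caseR}, \ref{main} and Section 5, at most two simple algebras are not generated by $2$ elements. They have dimensions $14$ and $26$, and are generated by $3$ elements. By \cite{CJZ}, $\psl_4$ is not generated by $2$ elements, so it is the first of them.

The algebraic group $F_4$, of dimension $52$, acts faithfully on $\gd$ by automorphisms. A generating pair would have trivial stabilizer, hence a dense orbit in $\gd\times\gd$. The characteristic polynomial of $\ad x$ would then be constant, and $\gd$ would be nilpotent by Engel's theorem. So $\gd$ is the second exception. The theorem is proved.

\subsubsection{\bf Proof of Corollary B}
Generating tuples form an open set. So the number of generators over an infinite field is the same as over its algebraic closure \cite[1.2.2]{Bo}. A cocycle is determined by its values on generators, so $\dim Z^1(L,V)\le2\dim V$ if $L$ has two generators. For $V$ irreducible and non-trivial, the coboundaries form a space of dimension $\dim V$. This gives the bound on $H^1(L,V)$, and taking $V=L$ gives the bound on $\operatorname{Der}L$.

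\end{document}
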